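\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{{\rm GL}}
\newcommand{\Nr}{{\rm Nr}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Dis}{{\rm D}}
\newcommand{\gp}[1]{\mathbf{#1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\vO}{\mathcal{O}}
\newcommand{\vp}{\mathfrak{p}}
\newcommand{\va}{\mathfrak{a}}
\newcommand{\vd}{\mathfrak{d}}
\newcommand{\Cond}{\mathbf{C}}
\newcommand{\cond}{\mathfrak{c}}
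\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\Re}{{\rm Re}}

\title{Subconvex bounds for Hecke twists over varying fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal representation of $\GL_n$ of bounded conductor over a number field which varies with fixed degree. We bound its twists by Hecke characters of essentially square conductor, saving a power of the analytic conductor of the character and keeping the convexity exponent in the discriminant. This gives subconvexity for the analogues in every rank of the $L$-values in Waldspurger's formula, once the conductor of such a character exceeds an arbitrarily small power of the discriminant. The proof uses no amplifier, hence no split primes.
\end{abstract}

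\maketitle
\tableofcontents

\section{Introduction}

\subsection{Period Formulas and Subconvexity over Varying Fields}

Fix a cuspidal representation $\pi$ of $\GL_n$ over a number field $\F$. Let $\E/\F$ be a quadratic extension and $\Omega$ a Hecke character of $\E$, with automorphic induction $\pi(\Omega)$. The function
$$ L(s,\pi\times\pi(\Omega))=L(s,\pi_{\E}\otimes\Omega) $$
has two sources of ramification, the discriminant $\Dis(\E)$ and the analytic conductor $\Cond(\Omega)$. Its convex bound at $s=1/2$ is $(\Dis(\E)\Cond(\Omega))^{n/4+\epsilon}$.

For $n=2$ and compatible central characters, Waldspurger's formula expresses the central value through a compact toric integral. Wu \cite{Wu} derived a subconvex bound from this formula, with particular attention to the exponent of $\Cond(\Omega)$. His amplifier requires many small primes split in $\E$, which he had to assume. Such primes are now supplied by the zero-free half-planes announced in \cite{Op,Liu}. Independently of them, the case $n=2$ is covered by the theorem of Michel \& Venkatesh \cite{MV}, made explicit by Humphries \& Yang \cite{HY}.

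For $n\geq 3$ the toric integral is no longer available. Nelson \cite{Ne} proved subconvexity in the archimedean aspect for all $n$ over $\Q$. Twists of prime conductor are treated for $n=3$ in \cite{Ber}, and conductors of even exponent are treated for unitary groups in \cite{HN}. In these works the field is fixed. A polynomial dependence on $\Dis(\E)$ would make such bounds subconvex only when $\Cond(\Omega)$ exceeds a large power of $\Dis(\E)$. Seen from $\F$, the variation of $\E$ belongs to the level aspect of $\GL_n\times\GL_2$, for which we refer to the discussion in \cite[\S 1.2]{AB}.

\subsection{Statement of Main Result}

We prove a bound in every rank which saves a power of $\Cond(\Omega)$ and loses nothing in $\Dis(\E)$. Analytic conductors are normalized so as not to contain the discriminant.

\begin{definition}
A Hecke character $\Omega$ is \emph{$B$-square} if every prime $\vp$ at which its conductor exponent $\cond(\Omega_{\vp})$ is odd satisfies $\Nr(\vp)\leq B$.
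\end{definition}

\begin{theorem}\label{MainThm}
Let $n\geq 2$, $n'\mid n$ and $d,B\geq 1$. Let $\E$ be a number field of degree $d$. Let $\pi$ resp.\ $\pi'$ be a unitary cuspidal representation of $\GL_n$ resp.\ $\GL_{n'}$ over $\E$, of analytic conductor at most $B$. For every $B$-square unitary Hecke character $\Omega$ of $\E$ and every $\epsilon>0$,
$$ L(1/2,\pi\times\pi'\otimes\Omega)\ll_{n,d,B,\epsilon}(\Dis(\E)\Cond(\Omega))^{\frac{nn'}{4}+\epsilon}\cdot\Cond(\Omega)^{-\frac{n'}{128n^3d^2}}. $$
\end{theorem}

\begin{corollary}\label{MainCor}
Fix a number field $\F$ and a unitary cuspidal representation $\pi$ of $\GL_n(\A_{\F})$, $n\geq 2$. Let $\E/\F$ run over the quadratic extensions with $\pi\not\simeq\pi\otimes\eta_{\E/\F}$, and $\Omega$ over the $B$-square unitary Hecke characters of $\E$. Then
$$ L(1/2,\pi\times\pi(\Omega))\ll_{\F,\pi,B,\epsilon}\Dis(\E)^{\frac n4+\epsilon}\Cond(\Omega)^{\frac n4-\delta+\epsilon},\qquad \delta=\frac{1}{512n^3[\F:\Q]^2}. $$
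For each fixed $\eta>0$, this is a subconvex bound in the range $\Cond(\Omega)\geq\Dis(\E)^{\eta}$.
\end{corollary}

Indeed $\pi_{\E}$ is cuspidal by \cite{AC}. Its conductor is bounded, because a completion of $\F$ has finitely many quadratic extensions. So Theorem \ref{MainThm} applies with $\pi'=1$.

\begin{remark}
\noindent (1) The result falls short of the full problem in two respects. It saves nothing in $\Dis(\E)$, so for class group characters at $s=1/2$ it is only the convex bound. It also excludes conductors containing a large prime to an odd power.

\noindent (2) There is no condition at the archimedean places. Corollary \ref{MainCor} therefore gives subconvexity for class group characters at $1/2+it$ with $|t|\geq\Dis(\E)^{\eta}$, and for unramified characters with infinity type of size $\geq\Dis(\E)^{\eta}$. It also applies to ring class characters whose conductor is a square, or a power of a fixed prime, of norm $\geq\Dis(\E)^{\eta}$.

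\noindent (3) The interest of the theorem lies in the exponent of $\Dis(\E)$. We have not optimized the saving, and for $n=2$ the bound of \cite{HY} is much stronger than Corollary \ref{MainCor}. Neither the Ramanujan conjecture nor a zero-free half-plane is assumed.
\end{remark}

We replace the toric integral by the Rankin--Selberg integral on $\GL_n\times\GL_n$ over $\E$. It pairs a cusp form $\varphi$, an automorphic form $\varphi'$ and a sum over the vectors of a lattice of rank $n$. We choose $\varphi$ and $\varphi'$ with the same Kirillov function at every ramified place. The lattice sum then consists of about $\Cond(\Omega)^{1/2}$ values of a character of conductor about $\Cond(\Omega)$, whatever the discriminant is. Burgess's method \cite{Bu} gives cancellation in it unless the lattice is degenerate. We describe degeneracy only by counting vectors of the lattice and of its dual. The $|\varphi|^2$-mean of such a count is again a Rankin--Selberg integral. Thus we never use reduction theory, a Sobolev inequality or a spectral expansion on the automorphic quotient, which are the usual sources of powers of $\Dis(\E)$.

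Several ingredients come from earlier work. The test vectors are localized vectors in the sense of Nelson \& Venkatesh \cite{NV}, as used in \cite{Ne,HN}; at the finite places they go back to Howe and Rodier \cite{Ro}. Pointwise cancellation in the lattice sums underlying mirabolic Eisenstein series was studied by Blomer \cite{Bl}. The use of these series to control the mass of small sets appears in \cite{ELMV}.

\subsection{Notations and Conventions}

Write $D=\Dis(\E)$ and $C=\Cond(\Omega)$. Implied constants may depend on $n,d,B$ and $\epsilon$. We write $X\lesssim Y$ if $X\ll(DC)^{\epsilon}Y$ for every $\epsilon>0$.

$\A$ is the ring of adeles of $\E$. It carries the standard character $\psi=\psi_{\Q}\circ\Tr$ and the self-dual measure, so that $\Vol(\E\backslash\A)=1$ and $\Vol(\vO_{\vp})=\Nr(\vd_{\vp})^{-1/2}$, where $\vd$ is the different. We put $\Nr(\vd_v)=1$ for $v\mid\infty$. The normalized absolute value on $\E_v$ is $|\cdot|_v$, and the usual one on $\R$ or $\mathbb{C}$ is $|\cdot|$. If $v\mid\infty$ and $\Omega_v(e^z)=e^{i\Re(\beta_vz)}$ with $\beta_v\in\E_v$, then $\Cond(\Omega_v)=(2+|\beta_v|)^{[\E_v:\R]}$.

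The group $\gp{G}=\GL_n$ acts on row vectors $x=(x',x_n)$. The stabilizer of $e=(0,\dots,0,1)$ is $\gp{P}$, the upper unipotent subgroup is $\gp{N}$, and the standard maximal compact subgroup at $v$ is $\gp{K}_v$. The principal congruence subgroups are $\gp{K}(\vp^r)$. We set
$$ u(y)=\begin{pmatrix}1_{n-1}&\\ y&1\end{pmatrix},\qquad g_x=x_n\,u(x'/x_n),\qquad\text{so that } eg_x=x. $$

\section{Miscellaneous Preliminaries}

\subsection{Kirillov Models}

Let $\Pi_v$ be an irreducible unitary generic representation of $\gp{G}(\E_v)$, realized in its $\psi_v$-Whittaker model. Let $dp$ be a right invariant measure on $\gp{N}\backslash\gp{P}$. Then
$$ \lVert W\rVert^2=\int_{\gp{N}\backslash\gp{P}}|W(p)|^2dp $$
is a $\gp{G}(\E_v)$-invariant norm \cite{Be,Ba}. For $v\mid\infty$, every $\kappa\in C_c^{\infty}(\gp{N}\backslash\gp{P},\psi_v)$ is the restriction of a smooth vector $W$ \cite{Ja,Ke}. A right invariant measure on $\gp{N}\backslash\gp{G}$ is defined by
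\begin{equation}\label{Meas}
\int_{\gp{N}\backslash\gp{G}}F(g)|\det g|_v\,dg=\int_{\E_v^n}\int_{\gp{N}\backslash\gp{P}}F(pg_x)\,dp\,dx .
\end{equation}
At a finite place we write $\psi_{\vp}(x)=\psi^0(\delta_{\vp}x)$, where $\delta_{\vp}$ generates $\vd_{\vp}$ and $\psi^0$ is unramified. The map $W\mapsto W({\rm diag}(\delta_{\vp}^{n-1},\dots,1)\,\cdot)$ takes the $\psi^0$-model to the $\psi_{\vp}$-model. It multiplies $|\det|_{\vp}$ on the support by $\Nr(\vd_{\vp})^{n(n-1)/2}$.

\subsection{Rankin--Selberg $L$-functions}\label{RS}

We use the standard analytic properties of these functions, together with Li's bound \cite{Li} (see \cite[\S 3]{HT} for number fields). For unitary cuspidal $\sigma,\sigma'$ of rank at most $n$ over $\E$, it says that $L(1+\epsilon,\sigma\times\sigma')$, and the residue at $1$ if there is a pole, are $\ll(D\Cond(\sigma)\Cond(\sigma'))^{\epsilon}$. The convex bound follows, so we may assume in Theorem \ref{MainThm} that $C$ is large.

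Let $k=n/n'$. Choose distinct $t_1,\dots,t_k\in[-1,1]$ with $t_1=0$, and put
$$ \Pi=\pi\otimes\Omega,\qquad \Sigma=\tilde\pi'|\cdot|^{-it_1}\boxplus\dots\boxplus\tilde\pi'|\cdot|^{-it_k},\qquad \omega=\omega_{\Pi}\,\omega_{\Sigma}^{-1}. $$
The local components of $\Sigma$ are irreducible, unitary and generic. If $k>1$, Eisenstein series realize $\Sigma$ in the space of automorphic forms. Their Whittaker coefficient is not identically zero, since the $L$-values at $1+i(t_j-t_l)$ in its denominator are finite \cite[Chapter 7]{Sh}. By \cite{BH}, the analytic conductor of $\Pi\times\tilde\Sigma$, discriminant included, is $\ll X_0^2$ with
$$ X_0=(DC)^{n^2/2}. $$
We shall prove, uniformly in the $t_j$, that
\begin{equation}\label{Goal}
L(1/2,\Pi\times\tilde\Sigma)=\prod_{j}L(1/2+it_j,\pi\times\pi'\otimes\Omega)\lesssim X_0^{1/2}H^{-1/4},\qquad H:=C^{\frac{1}{32n^2d^2}}.
\end{equation}
Theorem \ref{MainThm} follows on letting the $t_j$ tend to $0$ and taking a $k$-th root.

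Let $S$ consist of the places dividing $2\infty$ and those at which $\pi$, $\pi'$ or $\Omega$ is ramified. Write $a(\va)$, $a_{\Pi}(\va)$, $a_{\Sigma}(\va)$ for the Dirichlet coefficients of the partial $L$-functions $L^S$ of $\Pi\times\tilde\Sigma$, $\Pi\times\tilde\Pi$, $\Sigma\times\tilde\Sigma$. The unramified computation (\ref{Unr}) below and the Cauchy--Schwarz inequality give $a_{\Pi},a_{\Sigma}\geq0$ and $|a|^2\leq a_{\Pi}a_{\Sigma}$. Hence Li's bound gives
\begin{equation}\label{Abs}
\sum_{\va}\frac{|a(\va)|+a_{\Pi}(\va)+a_{\Sigma}(\va)}{\Nr(\va)^{1+\epsilon}}\ll D^{O(\epsilon)}.
\end{equation}

\subsection{Local Parameters}

To each $v\in S$ we attach a scale $\varrho_v\in\E_v^{\times}$, at which $\omega_v$ behaves like an additive character, and a normalized frequency $\tau_v$.

At $v\mid\infty$, put $\varrho_v=(2+|\beta_v|)^{-1/2}$ and define $\tau_v\in\E_v$ by $\omega_v(e^z)=e^{i\Re(\tau_vz/\varrho_v^2)}$. Then $\tau_v\varrho_v^{-2}=n\beta_v+O(1)$. Thus $\tau_v\ll1$, and either $|\tau_v|\geq1$ or $\varrho_v\gg1$.

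At a finite $\vp\in S$, let $\varrho_{\vp}$ generate $\vp^{r_{\vp}}$, where
$$ r_{\vp}=\max\left(1,\ \cond(\pi_{\vp}),\ \cond(\Sigma_{\vp}),\ \lceil\cond(\Omega_{\vp})/2\rceil\right). $$
There is $\beta_{\vp}\in\vO_{\vp}$ with $\Omega_{\vp}(1+z)=\psi^0(\beta_{\vp}z/\varrho_{\vp}^2)$ for $z\in\varrho_{\vp}\vO_{\vp}$. Choose $\tau_{\vp}\equiv n\beta_{\vp}\pmod{\varrho_{\vp}}$ dividing $\varrho_{\vp}$. Then
\begin{equation}\label{Lin}
\omega_{\vp}(1+z)=\psi^0(\tau_{\vp}z/\varrho_{\vp}^2),\qquad z\in\varrho_{\vp}\vO_{\vp}.
\end{equation}
Since $\Omega$ is $B$-square, the integer $2r_{\vp}-\cond(\Omega_{\vp})$ is bounded, and it vanishes unless $\Nr(\vp)\ll1$. Moreover ${\rm ord}_{\vp}(\tau_{\vp})\leq{\rm ord}_{\vp}(n)+2r_{\vp}-\cond(\Omega_{\vp})$. Therefore
\begin{equation}\label{Sizes}
\prod_{v\in S}|\varrho_v|_v^{-2}\asymp C,\qquad \prod_{\vp\in S}|\tau_{\vp}|_{\vp}\asymp1 .
\end{equation}
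By the divisor bound, $O(1)^{|S|}$ and $\prod_{\vp\in S}(2r_{\vp}+1)$ are $\ll C^{\epsilon}$.

We put $\chi_v=\omega_v$ for $v\mid\infty$ and $\chi_{\vp}=\omega_{\vp}\cdot1_{\vO_{\vp}^{\times}}$ for $\vp\in S$. Their product $\chi$ is a function on $\E_S=\prod_{v\in S}\E_v$.

\subsection{A Fourth Moment}

In this subsection $dy$ is Lebesgue measure at $v\mid\infty$, and gives $\vO_{\vp}$ mass one at $\vp$. Let $\nu=\prod_{v\in S}\nu_v$, where $\nu_{\vp}=1_{\vO_{\vp}}$. For $v\mid\infty$, $\nu_v\geq0$ is a fixed smooth function supported in $1/16\leq|y|\leq2$ and equal to $1$ on $1/8\leq|y|\leq9/8$. For $b\in\E_S$ put
$$ \langle b\rangle=\prod_{v\in S}\max\left(|b_v|_v,|\varrho_v|_v^2\right). $$

\begin{lemma}\label{Fourth}
Let $b_1,\dots,b_M\in\E_S$ be integral at the finite places and of modulus at most $1/64$ at the infinite ones. Put $F(y)=M^{-1}\sum_j\chi(y+b_j)$. Then
$$ \int_{\E_S}\nu(y)|F(y)|^4dy\lesssim C^{-1/2}\Big(M^{-2}\sum_{j\neq l}\langle b_j-b_l\rangle^{-1}\Big)^2+M^{-2}. $$
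\end{lemma}

\begin{proof}
Let $c_1,\dots,c_4$ be the $v$-components of four of the $b_j$, and put
$$ I_v=\int\nu_v(y)\chi_v(y+c_1)\chi_v(y+c_2)\overline{\chi_v(y+c_3)\chi_v(y+c_4)}\,dy,\qquad \Delta=\prod_{j\leq2<l}(c_j-c_l). $$
We claim that $I_v\ll|\varrho_v|_v|\Delta|_v^{-1/2}$. We may assume $\Delta\neq0$. Write
$$ R(y)=\frac1{y+c_1}+\frac1{y+c_2}-\frac1{y+c_3}-\frac1{y+c_4}=\frac{Q(y)}{\prod_j(y+c_j)}. $$
The polynomial $Q$ has degree at most $2$ and discriminant $4\Delta$. Hence $|Q(y)|_v\gg|\Delta|_v^{1/2}|y-y_0|_v$, where $y_0$ is the root nearest to $y$ in a splitting field. So the set $|Q(y)|_v\leq t$ has measure $\ll t|\Delta|_v^{-1/2}$.

At a finite place, replacing $y$ by $y+z$ with $z\in\varrho_v\vO_v$ multiplies the integrand by $\psi^0(\tau_vzR(y)/\varrho_v^2)$, by (\ref{Lin}). Only the $y$ with $|Q(y)|_v\leq|\varrho_v/\tau_v|_v$ survive the average over $z$, and the claim follows. At an infinite place the claim is trivial if $\varrho_v\gg1$, so suppose $|\tau_v|\geq1$. Replace $y$ by $y+\varrho_vz$ and average over $z$ against a fixed bump function of small support. The phase is $\Re(\tau_vzR(y)/\varrho_v)$ plus a function whose derivatives in $z$ are bounded. The average is therefore $\ll(1+|Q(y)|/\varrho_v)^{-10}$, and the claim follows by a dyadic decomposition.

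Since also $I_v\ll1$ and $|c_j-c_l|_v\leq1$, we obtain
\begin{equation}\label{Iv}
I_v\ll|\varrho_v|_v\prod_{j\leq2<l}\max\left(|c_j-c_l|_v,|\varrho_v|_v^2\right)^{-1/2}.
\end{equation}
Expand $|F|^4$, and let $G$ be the part in which the two unconjugated indices differ from the two conjugated ones. By inclusion-exclusion $|F|^4=G+O(M^{-1}|F|^2+M^{-2})$, whence $|F|^4\leq2G+O(M^{-2})$. Let $T$ be the symmetric matrix with entries $1_{j\neq l}\langle b_j-b_l\rangle^{-1/2}$. By (\ref{Iv}) and (\ref{Sizes}),
$$ \int\nu G\lesssim C^{-1/2}M^{-4}\Tr(T^4)\leq C^{-1/2}M^{-4}\Tr(T^2)^2. \qedhere $$
\end{proof}

\section{Local Estimations}

We fix $v\in S$ and omit it from the notation where possible. We construct unit vectors $W\in\Pi_v$ and $W'\in\Sigma_v$ with the same restriction $\kappa$ to $\gp{P}$, and compare their translates by $g_x$.

\subsection{Finite Place}

Let $r=r_{\vp}$. An integral matrix $\xi$ defines a character of $\gp{K}(\vp^r)$ by $\psi_{\xi}(1+Z)=\psi^0(\Tr(\xi Z)/\varrho^2)$. Let $J$ be the matrix with ones on the subdiagonal and zeros elsewhere.

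\begin{lemma}\label{LocalFin}
There are unit vectors $W,W'$, fixed by $\gp{K}(\vp^{2r})$ and with the same restriction $\kappa$ to $\gp{P}$, and a linear form $\lambda(x)=x_n+\ell(x')$ with coefficients in $\tau^{-1}\vO$, such that:
\begin{itemize}
\item[(1)] $|\det p|_{\vp}=(\Nr(\vd_{\vp})|\varrho|_{\vp}^{-2})^{n(n-1)/2}$ on the support of $\kappa$;
\item[(2)] $W(pg_x)\overline{W'(pg_x)}=\omega(\lambda(x))|\kappa(p)|^2$ for $p\in\gp{P}$, $x'\in\tau\varrho\vO^{n-1}$ and $x_n\in\vO^{\times}$;
\item[(3)] $\gp{K}(\vp^r)$ acts on $W'$ by $\psi_J$.
\end{itemize}
\end{lemma}

\begin{proof}
We may work with $\psi^0$. Let $t={\rm diag}(\varrho^{-2(n-1)},\dots,\varrho^{-2},1)$. The new vector $W_0$ of $\pi_{\vp}$ is fixed by $\gp{K}(\vp^r)$ and satisfies $W_0(1)\neq0$. The group $t\gp{K}(\vp^r)t^{-1}$ is the product of its intersections with $\gp{N}$ and with the lower triangular group. The conjugate of $\psi_J$ agrees with the Whittaker character on the first factor. It is trivial on the second, which fixes $W_0$. So the projection of $W_0$ to this character takes the value $W_0(1)$ at the identity. Hence $\psi_J$ occurs in $\pi_{\vp}$. In the same way it occurs in $\Sigma_{\vp}$, and we take a unit eigenvector $W'$ there.

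After twisting, $\psi_{J+\beta}$ occurs in $\Pi_{\vp}$. The matrix $J+\beta$ is cyclic over $\vO$. It is therefore $\gp{K}_{\vp}$-conjugate to its companion matrix $\xi$, which differs from $J$ only in the last column. Let $W$ be a unit eigenvector for $\psi_{\xi}$. The characters $\psi_{\xi}$ and $\psi_J$ agree on $\gp{P}\cap\gp{K}(\vp^r)$.

Let $\kappa$ be the restriction of either vector, and suppose $\kappa(h)\neq0$ with $h\in\GL_{n-1}$. Equivariance under the unipotent radical of $\gp{P}$ shows that the last row of $\varrho^2h$ is congruent to $(0,\dots,0,1)$ modulo $\varrho$. Up to right multiplication by $\gp{P}\cap\gp{K}(\vp^r)$, the matrix $\varrho^2h$ thus lies in the mirabolic subgroup of $\GL_{n-1}$. By induction, $\kappa$ is supported on $\gp{N}t(\gp{P}\cap\gp{K}(\vp^r))$. This proves (1). It also shows that the two restrictions agree after we multiply $W$ by a scalar of modulus one.

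For $y\in\tau\varrho\vO^{n-1}$, the element $u(y)$ fixes $W'$ and acts on $W$ by $\psi^0(\sum_jy_j\xi_{jn}/\varrho^2)$. By (\ref{Lin}) this equals $\omega(1+\ell(y))$, with $\ell(y)=\tau^{-1}\sum_jy_j\xi_{jn}$. Taking $y=x'/x_n$ gives (2).
\end{proof}

\subsection{Archimedean Place}

Put $T=\varrho^{-2}$ and $t={\rm diag}(T^{n-1},\dots,T,1)$. Let $\mathfrak{g},\mathfrak{n}$ be the real Lie algebras of $\gp{G},\gp{N}$. Let $\mathfrak{b}$ be that of the lower triangular subgroup of $\GL_{n-1}$. Fix a bump function $\kappa_0$ on $\mathfrak{b}$ of small support. Define $\kappa$, of norm one and supported on $\gp{N}t\exp(\mathfrak{b})$, by
$$ \kappa(ut\exp Z)={\rm const}\cdot\psi(u)\kappa_0(Z/\varrho),\qquad u\in\gp{N},\ Z\in\mathfrak{b}\text{ small}. $$
On its support $|\det p|_v\asymp|\varrho|_v^{-n(n-1)}$. Let $W\in\Pi_v$ and $W'\in\Sigma_v$ be the vectors which restrict to $\kappa$.

\begin{lemma}\label{Eigen}
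We have $\lVert UW\rVert\ll_UT^j$ for $U$ of order $j$ in the enveloping algebra. Moreover there is a real linear form $\xi$ on $\mathfrak{g}$, of norm $O(T)$, with
$$ \lVert ZW-i\xi(Z)W\rVert\ll T^{1/2}|Z|,\qquad Z\in\mathfrak{g}. $$
The same holds for $W'$, with another form $\xi'$.
\end{lemma}

\begin{proof}
We use a filtration familiar from Kostant's work \cite{Ko}. Let $\mathfrak{U}$ be the complexified enveloping algebra, $\mathfrak{Z}$ its center, and $\mathfrak{I}$ the right ideal generated by the $Z-d\psi(Z)$, $Z\in\mathfrak{n}$. For $U\in\mathfrak{I}$ and any Whittaker function $W_1$ we have $(UW_1)(1)=0$. Give the matrix unit $E_{jl}$ the height $l-j$. Give a monomial $U$ in the matrix units the weight ${\rm ord}(U)-{\rm ht}(U)$.

By the Poincar\'e--Birkhoff--Witt theorem, the graded space of $\mathfrak{U}/\mathfrak{I}$ is the ring of polynomials on the matrices with prescribed non-zero subdiagonal and zeros below it. Its generators have positive weight. The symbols of $\mathfrak{b}$ are the free entries outside the last column. The coefficients of the characteristic polynomial are symbols of elements of $\mathfrak{Z}$, and they determine the last column by a triangular system. (At a complex place this applies to each of the two factors of $\mathfrak{g}_{\mathbb{C}}$.) By induction on the weight, every monomial $U$ therefore satisfies
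$$ U\equiv\sum_mz_mU_m\pmod{\mathfrak{I}},\qquad {\rm ord}(z_m)+{\rm ord}(U_m)-{\rm ht}(U_m)\leq{\rm ord}(U)-{\rm ht}(U), $$
with $z_m\in\mathfrak{Z}$ and monomials $U_m$ in $\mathfrak{b}$. The infinitesimal characters of $\Pi_v$ and $\Sigma_v$ are $O(T)$, so $z_m$ acts by a scalar $O(T^{{\rm ord}(z_m)})$. Conjugation by $t$ multiplies a monomial by $T^{{\rm ht}}$. For every $W_1$ in the representation we get
\begin{equation}\label{Reduce}
(UW_1)(t)=\sum_mc_m\,T^{{\rm ord}(U)-{\rm ord}(U_m)}(U_mW_1)(t),
\end{equation}
with constants $c_m\ll1$ independent of $W_1$.

For $p\in\gp{P}$, apply (\ref{Reduce}) to $W_1=W(\cdot\,p)$ and to the monomials of ${\rm Ad}(p)U$. This expresses $(UW)(tp)$ through derivatives of $\kappa$ at $tp$. So $UW$ vanishes on $\gp{P}$ outside the support of $\kappa$. On the support we may take $p=1+O(T^{-1/2})$, and each derivative along $\mathfrak{b}$ costs $O(T^{1/2})$. The first assertion follows.

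For $U=Z$, the terms with ${\rm ord}(U_m)\geq1$ contribute $O(T^{1/2}|Z|)$ in norm, and so does the replacement of ${\rm Ad}(p)Z$ by $Z$. What remains is $c(Z)W$, for a complex-valued linear form $c$ of norm $O(T)$. Since $Z$ is skew-adjoint, $\Re\,c(Z)\ll T^{1/2}|Z|$. We take for $\xi$ the imaginary part of $c$.
\end{proof}

\begin{lemma}\label{LocalInf}
There is a linear form $\lambda(x)=x_n+\ell(x')$ with bounded coefficients such that, for $|x'|\ll\varrho/H$ and $|x_n|\asymp1$,
$$ \int_{\gp{N}\backslash\gp{P}}\left|W(pg_x)\overline{W'(pg_x)}-\omega(\lambda(x))|\kappa(p)|^2\right|dp\ll H^{-1}. $$
\end{lemma}

\begin{proof}
Let $y=x'/x_n$ and $Z=u(y)-1$. By Lemma \ref{Eigen} and unitarity, $u(y)W=e^{i\xi(Z)}W+O(H^{-1})$ in norm, and likewise for $W'$. Write $(\xi-\xi')(Z)=\Re(T\ell_0(y))$, where $\ell_0$ is $\E_v$-linear with bounded coefficients. This proves the estimate with $\omega(x_n)e^{i\Re(T\ell_0(y))}$ in place of $\omega(\lambda(x))$. If $|\tau|\geq1$ we take $\ell=\ell_0/\tau$, so that $\omega(1+\ell(y))=e^{i\Re(T\ell_0(y))}+O(T|y|^2)$. Otherwise $T\ll1$, and we take $\ell=0$.
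\end{proof}

\subsection{Size of the Determinant}

Let $\tilde W$ be the unit vector in the Whittaker model of $\tilde\Pi_v$ which is a positive multiple of $g\mapsto W(w_0\,{}^tg^{-1})$, where $w_0$ is the long Weyl element.

\begin{lemma}\label{Det}
For $W_1\in\{W,W',\tilde W\}$, $x_n\neq0$ and $0<\epsilon\leq1$ we have
$$ \int_{\gp{N}\backslash\gp{P}}|W_1(pg_x)|^2|\det pg_x|_v^{\epsilon}\,dp\ll\left(\Nr(\vd_v)|\varrho|_v^{-1}\right)^{O(\epsilon)}\max_j|x_j|_v^{n\epsilon}. $$
\end{lemma}

\begin{proof}
Write $g_x=p_0zk$ with $p_0\in\gp{P}$, $k\in\gp{K}_v$ and $z$ central, so that $|z|_v\asymp\max_j|x_j|_v$. By H\"older's inequality it suffices to bound $\int|W_1(pk)|^2|\det p|_v\,dp$. Let $p$ have the diagonal Iwasawa component $(a_1,\dots,a_{n-1},1)$. Then $\det p$ is, in absolute value, a product of positive powers of the $a_j/a_{j+1}$.

At a finite place, invariance under $\gp{K}(\vp^{2r})$ gives $|a_j/a_{j+1}|_v\leq\Nr(\vd_v)|\varrho|_v^{-2}$ on the support. At an infinite place, differentiating along the $j$-th simple root gives
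$$ |a_j/a_{j+1}|^m\,|W_1(pk)|\ll_m\sum_{U}|(UW_1)(pk)|, $$
where $U$ runs over the monomials of order $m$. We conclude by the first assertion of Lemma \ref{Eigen}. That assertion also holds for $\tilde W$, since the invariant norm is unique up to a scalar.
\end{proof}

\section{Proof of Main Theorem}

\subsection{Choice of the Global Data}

At $\vp\notin S$, let $W_{\vp},W_{\vp}'$ be the spherical vectors with value $1$ at the identity in the $\psi^0$-model. By \cite{JS}, we can normalize the measure at $\vp$ so that
\begin{equation}\label{Unr}
\int_{\gp{N}\backslash\gp{G}}W_{\vp}\overline{W_{\vp}'}(g)\,1_{\vO_{\vp}^n}(eg)|\det g|_{\vp}^s\,dg=\Vol(\vO_{\vp}^n)\,\Nr(\vd_{\vp})^{(s-1)\frac{n(n-1)}{2}}L(s,\Pi_{\vp}\times\tilde\Sigma_{\vp}).
\end{equation}
The same formula then holds for any pair of unramified generic representations. At $v\in S$ we use (\ref{Meas}). Together with $\Vol(\gp{N}(\E)\backslash\gp{N}(\A))=1$, this fixes a measure on $[\gp{G}]=\gp{G}(\E)\backslash\gp{G}(\A)$. Let $\varphi\in\Pi$ and $\varphi'\in\Sigma$ be the forms with Whittaker functions $\otimes W_v$ and $\otimes W_v'$.

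Define a box $\cH=\prod\cH_v\subset\A^n$ by
$$ \cH_v=\begin{cases}
\{x:\ |x_j|\leq\varrho_v/H\ (j<n),\ |\lambda_v(x)|\leq1\} & v\mid\infty,\\
\tau_v\varrho_v\vO_v^{n-1}\times\vO_v & v\in S\text{ finite},\\
\vO_v^n & v\notin S.
\end{cases} $$
For real $r>0$, we denote by $r\cH$ the box obtained by dilating the archimedean factors. Its volume is $r^{nd}\Vol(\cH)$. The $\lambda_v$ define a map $\lambda:\A^n\to\E_S$. On $\cH$ it is integral at the finite places, and there $\lambda(x)\equiv x_n\pmod{\varrho_{\vp}}$.

Let $w=\prod w_v$, where $w_{\vp}=1_{\cH_{\vp}}$. For $v\mid\infty$, $w_v\geq0$ is a fixed non-zero smooth function of $(Hx'/\varrho_v,\lambda_v(x))$, supported in $\cH_v\cap\{|\lambda_v(x)|\geq1/2\}$. Our test function is
$$ f(x)=w(x)\overline{\chi(\lambda(x))}. $$

Fix a smooth $h\geq0$ supported in $[1/2,2]$ with $\int h\,d^{\times}y=1$. Let $X_0/H\leq X\leq X_0H$, and put
$$ Y=(DC)^{n(n-1)/2}/X,\qquad V=\Vol(\cH)/Y. $$
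Thus $V$ is the expected number of points in $\cH$ of a lattice $\E^ng$ with $|\det g|=Y$. By (\ref{Sizes}), $\Vol(\cH)\asymp D^{-n/2}C^{-(n-1)/2}H^{-(n-1)d}$. Hence $V\asymp(X/X_0)\,C^{1/2}H^{-(n-1)d}$, and in particular
\begin{equation}\label{Vsize}
C^{1/2}H^{-(n-1)d-1}\ll V\ll C^{1/2}.
\end{equation}
The discriminant has cancelled. Finally we put
$$ \vartheta(g)=\frac1V\sum_{0\neq\gamma\in\E^n}f(\gamma g),\qquad d\mu=|\varphi(g)|^2h\Big(\frac{|\det g|}{Y}\Big)dg,\qquad d\mu'=|\varphi'(g)|^2h\Big(\frac{|\det g|}{Y}\Big)dg . $$

\subsection{Unfolding}

Fix a place $v_0\mid2$. Call a function $\Phi$ on $\A^n$ \emph{admissible} if it is the product of the $1_{\vO_{\vp}^n}$, $\vp\notin S$, and of a bounded measurable function on $\E_S^n$ with compact support in the region $\prod_{v\in S}\max_j|x_j|_v\ll(DC)^{O(1)}$. Call it \emph{regular} if moreover its support at $v_0$ lies in $\varrho_{v_0}\vO_{v_0}^{n-1}\times\vO_{v_0}^{\times}$. The functions $f$ and $|f|$ are regular. Put $D'=\prod_{\vp\notin S}\Nr(\vd_{\vp})^{n(n-1)/2}$.

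\begin{lemma}\label{Unfold}
For regular $\Phi$ we have
\begin{multline*}
\int_{[\gp{G}]}\varphi\overline{\varphi'}(g)\sum_{\gamma\neq0}\Phi(\gamma g)\,|\det g|\,h\Big(\frac{|\det g|}{Y}\Big)dg\\
=\sum_{\va}\frac{a(\va)}{\Nr(\va)}\int_{\A^n}\Phi(x)\int_{\gp{N}_S\backslash\gp{P}_S}W_S\overline{W_S'}(pg_x)\,h\Big(\frac{D'|\det pg_x|_S}{Y\Nr(\va)}\Big)dp\,dx .
\end{multline*}
The analogous formula holds for the pair $(\varphi',\varphi')$ and regular $\Phi$. It holds for $(\varphi,\varphi)$ and $(\tilde\varphi,\tilde\varphi)$ and all admissible $\Phi$, where $\tilde\varphi(g)=\varphi({}^tg^{-1})$ corresponds to the unit vectors $\tilde W_v$.
\end{lemma}

\begin{proof}
The sum over $\gamma$ unfolds the integral to $\gp{P}(\E)\backslash\gp{G}(\A)$. We apply Parseval's identity along the columns of $\gp{N}$, starting from the last one. At each step the trivial character contributes a term containing the constant term along the unipotent radical $\gp{U}$ of a standard maximal parabolic subgroup. If these terms vanish, we arrive at the integral of the Whittaker functions over $\gp{N}(\A)\backslash\gp{G}(\A)$, and (\ref{Meas}) and (\ref{Unr}) give the formula. For the diagonal pairs we may take $\Phi\geq0$, and the result is finite by (\ref{Abs}) and Lemma \ref{Det}. Convergence for the mixed pair follows by Cauchy--Schwarz.

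It remains to show that the constant term of $\varphi'$ along $\gp{U}$ vanishes at $g$ whenever $eg$ lies in the support of a regular function. We work at $v_0=\vp$. If the constant term does not vanish, then $\psi_J$ is trivial on $g^{-1}\gp{U}g\cap\gp{K}(\vp^r)$, by Lemma \ref{LocalFin} (3). Now $g^{-1}\gp{U}g=1+{\rm Hom}(\E_{\vp}^n/L,L)$ for a proper subspace $L$ containing $eg$. Triviality of $\psi_J$ implies that $J$ stabilizes the reduction of $L\cap\vO_{\vp}^n$ modulo $\vp$. This reduction contains $e$, which is a cyclic vector for $J$. We have a contradiction.

For $\tilde\varphi$ the formula holds a priori up to a positive constant. Replace $h$ by $|\det g|^{s-1}$ and take the residue at $s=1$, for smooth $\Phi$. On the left we get a fixed multiple of $\int\Phi$ times the squared Petersson norm \cite{JS}, which is the same for $\varphi$ and $\tilde\varphi$. On the right we get $\int\Phi$ times the residue of $L^S(s,\Pi\times\tilde\Pi)$ in both cases. So the constant is $1$.
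\end{proof}

\begin{corollary}\label{Siegel}
For admissible $\Phi\geq0$ we have
$$ \int\sum_{\gamma\neq0}\Phi(\gamma g)\,d\mu\lesssim Y^{-1}\!\int\Phi,\qquad \int\sum_{\gamma\neq0}\Phi(\gamma\,{}^tg^{-1})\,d\mu\lesssim Y\!\int\Phi,\qquad \mu([\gp{G}])\lesssim1 . $$
These bounds remain valid if $\vO_{\vp}^n$ is replaced by $\vd_{\vp}^{-1}\vO_{\vp}^n$ for all $\vp\notin S$. The first one holds for $\mu'$ if $\Phi$ is regular.
\end{corollary}

\begin{proof}
In Lemma \ref{Unfold}, use $h(y)\ll y^{\epsilon}$, then (\ref{Abs}) and Lemma \ref{Det}. For the second bound, first substitute ${}^tg^{-1}$ for $g$, which inverts $Y$. Replacing $\vO_{\vp}$ by $\vd_{\vp}^{-1}$ is a central translation; it preserves $|\varphi|$ and multiplies $Y$ by $D^{O(1)}$. For the total mass, take for $\Phi$ the characteristic function of a box $r\cH$ whose volume is a large constant times $Y$. By Minkowski's theorem the sum over $\gamma$ is then at least $1$ on the support of $\mu$.
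\end{proof}

\subsection{Reduction to a Character Sum}

\begin{lemma}\label{Reduction}
There is a smooth $\phi\geq0$, independent of $X$, with $\int\phi\,d^{\times}y=1$, with support in $y\asymp1$ and with bounded derivatives, such that
$$ \cS(X):=\sum_{\va}\frac{a(\va)}{\Nr(\va)}\,\phi\Big(\frac{\Nr(\va)}{X}\Big)\lesssim H^{-1}+\Big(\int|\vartheta|\,d\mu\Big)^{1/2}. $$
\end{lemma}

\begin{proof}
Let $I$ be the integral of Lemma \ref{Unfold} for $\Phi=f/\Vol(\cH)$. By Cauchy--Schwarz, and by Corollary \ref{Siegel} for $\mu'$ and $|f|$,
$$ I\ll\Big(\int|\vartheta|\,d\mu\Big)^{1/2}\Big(\int|\vartheta|\,d\mu'\Big)^{1/2}\lesssim\Big(\int|\vartheta|\,d\mu\Big)^{1/2}. $$
On the unfolded side, replace $W_S\overline{W_S'}(pg_x)$ by $\chi(\lambda(x))|\kappa_S(p)|^2$. For $x$ in the support of $f$, the difference $\mathcal{E}(p)$ satisfies $\int|\mathcal{E}|\,dp\ll H^{-1}$, by Lemmas \ref{LocalFin} and \ref{LocalInf}. By Lemma \ref{Det} with $\epsilon=1$ we also have $\int|\mathcal{E}|\,|\det pg_x|_S\,dp\ll(DC)^{O(1)}$. The bound $h(y)\ll y^{\epsilon}$, H\"older's inequality and (\ref{Abs}) show that the replacement costs $\lesssim H^{-1}$.

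What remains is $c\,\cS(X)$, where $c=\int|f|/\Vol(\cH)\gtrsim1$, and $\phi(y)$ is the mean of $h(\rho/y)$ with
$$ \rho=D'|\det pg_x|_S\,(DC)^{-n(n-1)/2}. $$
The mean is taken for the probability measure proportional to $|f(x)|\,|\kappa_S(p)|^2dp\,dx$. On its support $\rho\asymp1$, by (\ref{Sizes}) and the description of the supports of the $\kappa_v$. This gives the stated properties of $\phi$.
\end{proof}

\subsection{Bound of the Character Sum}

We use nothing about $\mu$ beyond Corollary \ref{Siegel}.

\begin{proposition}\label{CharSum}
We have $\int|\vartheta|\,d\mu\lesssim H^{-1}$.
\end{proposition}

\begin{proof}
Write $\Lambda=\E^ng$ with $|\det g|\asymp Y$. Let $\cN(r)$ be the number of non-zero points of $\Lambda$ in $r\cH$. Put
$$ A=H^{7nd-1},\qquad V_0=V(AH)^{-nd}. $$
By (\ref{Vsize}) and the definition of $H$,
\begin{equation}\label{Ranges}
V_0\gg C^{1/4},\qquad A^{nd}V/C\ll H^{-1}.
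\end{equation}
Let $\cA$ be the set of rational primes in $[A,2A]$ lying below no place of $S$. Since $|S|\ll\log C$, we have $|\cA|\gg A/\log A$. Let $\cB=\Lambda\cap(AH)^{-1}\cH$. By the pigeonhole principle in $\A^n/\Lambda$, we have $|\cB|\gg V_0$. Let $\alpha\in\E_S$ be equal to $A$ at the infinite places and to $1$ at the finite ones.

\medskip
\noindent\textbf{Step 1: Degenerate lattices.} Let $\mathcal{Z}$ be the set of $z\in4A\cH$ with $|\lambda_v(z)|_v\leq|\alpha_v\varrho_v^2|_v$ for all $v\in S$. Its volume is $\ll A^{nd}\Vol(\cH)/C$. Call $\Lambda$ \emph{good} if
$$ \Lambda\cap\mathcal{Z}=\{0\},\qquad \cN(1)\leq HV,\qquad \mathcal{M}:=\sum_{0\neq b\in\Lambda\cap2(AH)^{-1}\cH}\langle\alpha\lambda(b)\rangle^{-1}\leq H^{d+1}V_0 . $$
As $b$ runs over the box $2(AH)^{-1}\cH$, the element $\alpha\lambda(b)$ is uniformly distributed in $\vO_{\vp}$ at a finite place, and in the disc of radius $2/H$ at an infinite one. The mean of $\langle\alpha\lambda(b)\rangle^{-1}$ over this box is therefore $\lesssim H^d$. By Corollary \ref{Siegel}, Markov's inequality and (\ref{Ranges}), the lattices which are not good have $\mu$-measure $\lesssim H^{-1}$.

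Let $\cH^{\circ}$ be the box dual to $\cH$; its volume is $\ll\Vol(\cH)^{-1}$. Choose a non-negative Schwartz majorant of $1_{\cH}$ whose Fourier transform is $\ll\Vol(\cH)1_{\cH^{\circ}}$. Poisson summation gives
$$ \vartheta(g)\ll1+\#\{\gamma\neq0:\ \gamma\,{}^tg^{-1}\in\cH^{\circ}\}. $$
The last term has $\mu$-integral $\lesssim V^{-1}$, by Corollary \ref{Siegel}. So the lattices which are not good contribute $\lesssim H^{-1}$. From now on $\Lambda$ is good.

\medskip
\noindent\textbf{Step 2: Shifts.} For $a\in\cA$ and $b\in\cB$ we have $ab\in2H^{-1}\cH$, hence $w(x+ab)=w(x)+O(H^{-1})$. Both $w(x+ab)$ and $w(x)$ vanish unless $0\neq x\in2\cH$. We shift the sum defining $\vartheta$ by $ab$ and average over $a$ and $b$. Put
$$ y(x,a)=\alpha\lambda(x)/a,\qquad F(y)=\frac1{|\cB|}\sum_{b\in\cB}\chi(y+\alpha\lambda(b)). $$
Since $a$ is a unit at the finite places of $S$, we have $\chi(\lambda(x+ab))=\chi(a/\alpha)\,\chi(y(x,a)+\alpha\lambda(b))$. This gives
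\begin{equation}\label{Shift}
V\vartheta(g)\ll\frac1{|\cA|}\sum_{(x,a)}|F(y(x,a))|+\frac{\cN(2)}{H}+\cN(A^{-1}).
\end{equation}
The sum is over $a\in\cA$ and $x\in\Lambda$ with $w(x)\neq0$, omitting the pairs for which $x/a\in A^{-1}\cH$. The omitted pairs account for the last term. At the infinite places we have $1/4\leq|y(x,a)|\leq1$ and $|\alpha\lambda(b)|\leq H^{-1}$.

\medskip
\noindent\textbf{Step 3: Spacing.} Let $\mathcal{C}\subset\E_S$ be the product of the $\varrho_{\vp}^2\vO_{\vp}$ and of the discs of radius $\varrho_v^2/8$, $v\mid\infty$. For the measure of Lemma \ref{Fourth} it has mass $\asymp C^{-1}$. For $y=y(x,a)$ we have
\begin{equation}\label{Const}
|F(y+z)|=|F(y)|+O(H^{-1}),\qquad z\in\mathcal{C}.
\end{equation}
Indeed $\chi_{\vp}$ is periodic modulo $\varrho_{\vp}^2$. At $v\mid\infty$, the quotient $\chi_v(y+z+c)/\chi_v(y+c)$ varies by $O(\varrho_v^{-2}|z|H^{-1})$ as $c$ runs over $|c|\leq H^{-1}$.

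The sets $y(x,a)+\mathcal{C}$ are pairwise disjoint. For suppose that those of $(x_1,a_1)$ and $(x_2,a_2)$ meet. Then $a_2x_1-a_1x_2\in\mathcal{Z}$, so $a_2x_1=a_1x_2$. If $a_1=a_2$, the two pairs coincide. Otherwise $m_1a_1+m_2a_2=1$ for some integers $m_1,m_2$, and $x_1/a_1=m_1x_1+m_2x_2$ has its finite components in $\cH$. Then $x_1/a_1\in A^{-1}\cH$, and the pair was omitted.

\medskip
\noindent\textbf{Step 4: Conclusion.} The sum in (\ref{Shift}) has at most $|\cA|\,\cN(1)\leq|\cA|HV$ terms. By (\ref{Const}), disjointness and H\"older's inequality,
$$ \sum_{(x,a)}|F(y(x,a))|\ll\frac{|\cA|\,\cN(1)}{H}+(|\cA|HV)^{3/4}\Big(C\int\nu|F|^4\Big)^{1/4}. $$
Differences of elements of $\cB$ lie in $2(AH)^{-1}\cH$. So Lemma \ref{Fourth} and (\ref{Ranges}) give
$$ \int\nu|F|^4\lesssim C^{-1/2}(\mathcal{M}/|\cB|)^2+|\cB|^{-2}\ll C^{-1/2}H^{2d+2}. $$
Inserting these bounds in (\ref{Shift}) and using (\ref{Vsize}), we find
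$$ \vartheta(g)\lesssim\Big(\frac{H^{(n+1)d+6}}{A}\Big)^{1/4}+\frac{\cN(2)}{HV}+\frac{\cN(A^{-1})}{V}. $$
The first term is at most $H^{-1}$, because $7nd-1\geq(n+1)d+10$ for $n\geq2$. By Corollary \ref{Siegel}, each of the three terms has $\mu$-integral $\lesssim H^{-1}$.
\end{proof}

\subsection{Finalizing the Proof}

Lemma \ref{Reduction} and Proposition \ref{CharSum} give
$$ \cS(X)\lesssim H^{-1/2}\qquad\text{for } X_0/H\leq X\leq X_0H. $$
For smaller $X$ we have $\cS(X)\lesssim1$ by (\ref{Abs}). Put $X_1=X_0H^{1/2}$ and $\hat\phi(z)=\int\phi(y)y^zd^{\times}y$. Let $\epsilon$ be small and $|s-1/2|\leq2\epsilon$. Mellin inversion gives
\begin{equation}\label{Mellin}
\int_0^{X_1}\cS(X)X^{1-s}d^{\times}X=\frac1{2\pi i}\int_{\Re z=2}L^S(z,\Pi\times\tilde\Sigma)\,\hat\phi(z-1)\frac{X_1^{z-s}}{z-s}\,dz .
\end{equation}
Up to a factor $(DC)^{O(\epsilon)}$, which we suppress from now on, the left side is
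$$ \ll(X_0/H)^{1/2}+X_1^{1/2}H^{-1/2}\ll X_0^{1/2}H^{-1/4}. $$

If $\vp\in S$ has large norm, then $\pi_{\vp},\pi_{\vp}'$ are unramified and $\Omega_{\vp}$ is ramified, so the local $L$-factor is $1$. Hence $L^S/L$ is a product of $O(1)$ factors $1-cq^{-z}$, with $c$ and $q$ bounded.

We move the contour in (\ref{Mellin}) to $\Re z=\epsilon$. By the convex bound, the new integral is $\ll X_0X_1^{-1/2}=X_0^{1/2}H^{-1/4}$. We cross a pole of $L$ only if $n'=n$ and $\pi\otimes\Omega\simeq\tilde\pi'|\cdot|^{it}$. In that case a comparison of central characters gives $|t|\gg C^{1/d}$. By Li's bound and the rapid decay of $\hat\phi$, this pole contributes $\ll X_1^{1/2}C^{-1}$. The residue at $z=s$ is $L^S(s,\Pi\times\tilde\Sigma)\hat\phi(s-1)$. We have $\hat\phi(s-1)\gg1$, because $\phi\geq0$ is supported in $y\asymp1$ and $\epsilon$ is small. Therefore
$$ L^S(s,\Pi\times\tilde\Sigma)\ll X_0^{1/2}H^{-1/4},\qquad |s-1/2|\leq2\epsilon . $$
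There is a circle about $1/2$, of radius between $\epsilon$ and $2\epsilon$, on which $L^S/L\gg_{\epsilon}1$. The maximum principle now gives (\ref{Goal}), and with it Theorem \ref{MainThm}. \qed

\end{document}
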